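\documentclass[12pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\tr}{\operatorname{trace}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title[Sharp growth in the corona theorem]
{Sharp dimensional growth in the operator-valued corona theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it 2020 Mathematics Subject Classification.}
Primary 30H80, 47B35, Secondary 30H35, 60G46}

\begin{abstract}
We determine the best bound in the matrix corona theorem up to absolute
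constants. An analytic function $F$ with $n$ rows and
$\delta^2I\le FF^*\le I$ has an analytic right inverse of norm at most
$C\delta^{-n-1}\sqrt{(1+\log\frac1\delta)(1+n\log\frac1\delta)}$, and this
is sharp for all $n$ and all $0<\delta<1$. In particular, the bound
$\delta^{-2}\log\frac1\delta$ in Carleson's corona theorem is optimal, and
the operator corona theorem fails for every $\delta<1$. For co-inner
symbols, the result gives the exact dimensional relation between the strong
BMO norm and the distance of the Hankel norm from $1$. We also show that
Treil's integral condition in Wolff's problem on ideals of $H^\infty$ is
necessary.
\end{abstract}
\maketitle

\section{Introduction}

Let $\D$ be the unit disc, and let $m$ be normalized Lebesgue measure on
its boundary $\T$. Suppose that $f_1,f_2,\dots\in H^\infty$ satisfy
\begin{equation}\label{scalar}
 \delta^2\le\sum_j|f_j(z)|^2\le1\qquad(z\in\D)
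\end{equation}
for some $0<\delta<1$. By Carleson's corona theorem \cite{C}, extended to
infinite sequences in \cite{R,To,U}, there is a bounded $\ell^2$-valued
analytic function $(g_j)$ with $\sum_jf_jg_j=1$. Uchiyama \cite{U} showed
that, for $\delta\le1/2$, it can be chosen with norm at most
\begin{equation}\label{uchiyama}
 C\delta^{-2}\log\frac1\delta .
\end{equation}
Treil \cite{T2} proved that no bound better than
$c\,\delta^{-2}\log\log\frac1\delta$ is possible. To our knowledge, the gap
between these two estimates has remained open.

We now turn to the operator-valued case. Let $\h$ and $\mathcal K$ be
separable Hilbert spaces. For $F\in H^\infty(\LL(\h,\mathcal K))$ put
$$
 \kappa(F)=\inf\{\|G\|_\infty:\ G\in H^\infty(\LL(\mathcal K,\h)),\ FG=I\}.
$$
The Toeplitz corona theorem \cite{A,SF,Sc,R} states that
\begin{equation}\label{toeplitz}
 \kappa(F)^{-1}=\inf\{\|P_+(F^*h)\|_2:\ h\in H^2(\mathcal K),\ \|h\|_2=1\},
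\end{equation}
where $P_+$ is the Riesz projection. The counterpart of (\ref{scalar}) is
\begin{equation}\label{corona}
 \delta^2I\le F(z)F(z)^*\le I\qquad(z\in\D).
\end{equation}
We denote by $C(n,\delta)$ the supremum of $\kappa(F)$ over all $F$ with
$\mathcal K=\C^n$ which satisfy (\ref{corona}). Throughout, we write
$$
 L=\log\frac1\delta ,
$$
and the symbols $\lesssim$, $\gtrsim$, $\approx$ hide absolute constants
only.

That $C(n,\delta)$ is finite is due to Fuhrmann \cite{F} and Vasyunin (see
\cite{To}). The best upper estimate known to us is
\begin{equation}\label{trent}
 C(n,\delta)\lesssim nL\,\delta^{-n-1}\qquad(\delta^2\le1/e),
\end{equation}
see Trent \cite{Tr} and Treil and Wick \cite{TW}. Treil showed that
(\ref{corona}) does not imply $\kappa(F)<\infty$ when $\dim\mathcal K=\infty$
\cite{T1}, and that $C(n,\delta)$ grows exponentially in $n$ \cite{T3}. His
examples require $\delta$ to be small, and we know of no earlier
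counterexample with $\delta$ close to $1$.

These questions can be phrased in terms of operator-valued BMO. Let
$\Theta\in H^\infty(\LL(\h,\C^n))$ be \emph{co-inner}, that is,
$\Theta\Theta^*=I$ almost everywhere on $\T$. Let
$H_{\Theta^*}h=(I-P_+)(\Theta^*h)$ be the vector Hankel operator with symbol
$\Theta^*$, and put
\begin{equation}\label{garsia}
 \|\Theta^*\|_*^2=\sup_{z\in\D,\ |e|=1}\int_\T
 |(\Theta(t)-\Theta(z))^*e|^2\,\frac{1-|z|^2}{|t-z|^2}\,dm(t).
\end{equation}
This is the conformally invariant form of the strong BMO norm, whose dyadic
version is called $\mathrm{SBMO^d}$ in \cite{BP}. Expanding the square in
(\ref{garsia}) and using (\ref{toeplitz}), one finds
\begin{equation}\label{dictionary}
 1-\|\Theta^*\|_*^2=\inf_{z\in\D,\ |e|=1}|\Theta(z)^*e|^2,
 \qquad 1-\|H_{\Theta^*}\|^2=\kappa(\Theta)^{-2}.
\end{equation}
So the corona problem asks how close to $1$ the Hankel norm can be when the
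strong BMO norm is given. The linear comparison of strong BMO norms with
Hankel operators, paraproducts and sweeps leads to powers of $\log(n+1)$,
see \cite{NTV,NPTV} and the work of Blasco and Pott \cite{BP}. The corona
problem is a nonlinear version of that comparison.

We pursue two goals. The first and main one is to show that
\begin{equation}\label{main}
 C(n,\delta)\approx\delta^{-n-1}\sqrt{(1+L)(1+nL)}
 \qquad(n\ge1,\ 0<\delta<1).
\end{equation}
The lower bound is attained by co-inner functions of size $n\times(n+1)$.
For $n=1$, this says that (\ref{uchiyama}) is sharp, already for two
functions. For fixed $\delta$, the true order of growth is
$\sqrt n\,\delta^{-n}$, so that (\ref{trent}) can be improved by a factor
$\sqrt n$. Letting $n\to\infty$, we see that the operator corona theorem
fails for every $\delta<1$.

The second goal concerns Wolff's problem on ideals. Let
$\psi:[0,\infty)\to[0,\infty)$ be nonincreasing, let $F=(f_1,f_2,\dots)$ be
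analytic with $|F|\le1$, and suppose that $g\in H^\infty$ satisfies
\begin{equation}\label{ideal}
 |g(z)|\le|F(z)|^2\,\psi\big(\log|F(z)|^{-2}\big)\qquad(z\in\D).
\end{equation}
Treil proved that $Ff=g$ has a bounded analytic solution if
$\int_0^\infty\psi<\infty$ \cite{T4}, and that it need not have one if
$\psi=1$ \cite{T2}. We show that his integral condition is necessary.

Section 2 contains the upper bound in (\ref{main}). Its framework is Wolff's
duality argument in the form given by Treil and Wick \cite{TW}, including
the use of $\log\det FF^*$ and of the projection onto $\ker F$. The new
ingredient is a dimension-free Carleson estimate on the region where
$\det FF^*$ is close to its lower bound.

In Section 3, we prove the lower bound. The examples are built as Hardy
martingales \cite{G} and moved to the disc by a lacunary substitution, a
technique taken from \cite{Bou,BS}. A martingale version of the corona
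problem goes back to Varopoulos \cite{V}. In our examples the determinant
returns to its lower bound about $nL$ times. Each visit adds a term of the
same argument to a sum of products of martingale coefficients, which is an
analytic relative of the bilinear sweep of \cite{BP}. Section 4 applies the
same construction to ideals.

\section{The upper estimate}

We write $\Delta=\partial\dbar$ and $d\mu=\frac2\pi\log\frac1{|z|}\,dA(z)$.
Green's formula reads
\begin{equation}\label{green}
 \int_\T u\,dm-u(0)=\int_\D\Delta u\,d\mu .
\end{equation}
In this section, $F$ is analytic in a neighbourhood of $\overline\D$, takes
values in $\LL(\h,\C^n)$, and satisfies $FF^*\ge\delta^2I$ there. Put
\begin{gather*}
 S=(FF^*)^{-1},\qquad\Phi=F^*S,\qquad\Pi=I-\Phi F,\qquad b=S^{1/2}F'\Pi,\\
 X=\log\det(\delta^{-2}FF^*),\qquad Q=I-\delta^2S .
\end{gather*}
Then $\Pi$ is the orthogonal projection onto $\ker F$, $Q\ge0$, and
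$\|\Phi\|=\|S^{1/2}\|\le\delta^{-1}$. Differentiation gives
\begin{equation}\label{derivatives}
 \partial S=-SF'\Phi,\qquad\dbar\Phi=\Pi F'^*S,\qquad
 \partial\Pi=-\Phi F'\Pi .
\end{equation}
Since $\partial X=\tr(F'\Phi)$ and $\partial\tr S=-\tr(SF'\Phi)$, we obtain
$$
 \Delta X=\|b\|_\HS^2,\qquad
 \Delta\tr S=\|S^{1/2}F'\Phi\|_\HS^2-\|S^{1/2}b\|_\HS^2 .
$$
Therefore
\begin{equation}\label{sigma}
 \sigma_F:=\Delta(X-\tr Q)
 =\|Q^{1/2}b\|_\HS^2+\delta^2\|S^{1/2}F'\Phi\|_\HS^2 .
\end{equation}
The function $X-\tr Q$ can be as large as a multiple of $nL$. Nevertheless,
the following estimate does not involve $n$.

\begin{lemma}\label{bottom}
Suppose that $\delta^2I\le FF^*\le e^Y\delta^2I$ in a neighbourhood of
$\overline\D$, where $Y>0$. Then for each scalar polynomial $p$,
$$
 \int_\D e^{-X/2}\sigma_F\,|p|^2\,d\mu\le2eY\|p\|_2^2 .
$$
\end{lemma}

\begin{proof}
Let $y_1\ge\dots\ge y_n$ be the eigenvalues of $\log(\delta^{-2}FF^*)$. They
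lie in $[0,Y]$. For $q\in[0,1]$, put $\omega(q)=q+(1-q)\log(1-q)\ge0$. If
$y\ge0$, then
$$
 \max_{0\le q\le1}\,(qy-\omega(q))=y-1+e^{-y},
$$
and the maximum is attained at $q=1-e^{-y}$. For $R>0$, define
$$
 \Psi_R=\max\Big\{\sum_{j=1}^n\big(q_jy_j-\omega(q_j)\big):\
 1\ge q_1\ge\dots\ge q_n\ge0,\ \sum_{j=1}^nq_j\le R\Big\}.
$$
This function is continuous, and $0\le\Psi_R\le RY$. Each sum
$y_1+\dots+y_k$ is subharmonic, because it differs by a constant from
$\log\|\wedge^kF\|^2$. With $q_{n+1}=0$, we have
$$
 \sum_jq_jy_j=\sum_k(q_k-q_{k+1})(y_1+\dots+y_k),
$$
so $\Psi_R$ is subharmonic as well.

On the open set $\{X<R\}$, the choice $q_j=1-e^{-y_j}$ is admissible, since
$q_j\le y_j$. Thus $\Psi_R=X-\tr Q$ and $\Delta\Psi_R=\sigma_F$ on this set.

Now we use Uchiyama's argument. If $\Psi$ is smooth and subharmonic with
$0\le\Psi\le A$, then $\Delta(e^{\Psi/A}|p|^2)\ge A^{-1}|p|^2\Delta\Psi$.
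Hence $\int_\D|p|^2\Delta\Psi\,d\mu\le eA\|p\|_2^2$ by (\ref{green}).
Applying this to mollifications of $\Psi_R$ and using Fatou's lemma, we get
$$
 \int_{\{X<R\}}\sigma_F|p|^2\,d\mu\le eRY\|p\|_2^2 .
$$
Multiply by $\frac12e^{-R/2}$ and integrate over $R>0$.
\end{proof}

In the next two lemmas, (\ref{corona}) is assumed to hold in a neighbourhood
of $\overline\D$. The second term in Lemma \ref{hside} is a matrix Carleson
embedding, for which one would normally lose a power of $\log(n+1)$. We
avoid this loss by adjoining the test function to $F$ as an extra column.

\begin{lemma}\label{hside}
For each $\C^n$-valued polynomial $h$,
$$
 \int_\D e^{-X/2}\Big(|S^{1/2}(h'-F'\Phi h)|^2+|\Pi F'^*Sh|^2\Big)\,d\mu
 \lesssim\delta^{-2}(1+L)\|h\|_2^2 .
$$
\end{lemma}

\begin{proof}
We may assume $h\ne0$. By the Fej\'er--Riesz theorem, there is a polynomial
$p$ without zeros in $\overline\D$ such that $|p|^2=|h|^2+\|h\|_2^2$ on $\T$.
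Then $\|p\|_2^2=2\|h\|_2^2$, and $k=h/p$ satisfies $|k|<1$ in a neighbourhood
of $\overline\D$. By (\ref{sigma}),
$$
 |S^{1/2}(h'-F'\Phi h)|\le\delta^{-1}\big(|h'|+\sigma_F^{1/2}|p|\big).
$$
Since $\int_\D|h'|^2d\mu\le\|h\|_2^2$, Lemma \ref{bottom} with $Y=2L$ takes
care of the first term.

For the second term, consider $\tilde F=(F,\delta k)$, with values in
$\LL(\h\oplus\C,\C^n)$, and mark the associated objects by a tilde. We have
$\tilde F\tilde F^*=FF^*+\delta^2kk^*$, which lies between $\delta^2I$ and
$2I$. With $d=1+\delta^2\langle Sk,k\rangle\in[1,2]$,
$$
 \tilde X=X+\log d,\qquad\tilde Sk=d^{-1}Sk .
$$
Moreover,
$$
 \tilde S\tilde Q=\tilde S(\tilde F\tilde F^*-\delta^2I)\tilde S
 \ge\delta^2(\tilde Sk)(\tilde Sk)^* .
$$
As $\ker F\oplus\{0\}\subseteq\ker\tilde F$, we also have
$\tilde F'\tilde\Pi\tilde F'^*\ge F'\Pi F'^*$. Consequently
$$
 \sigma_{\tilde F}\ge\tr\big(\tilde F'\tilde\Pi\tilde F'^*\tilde S\tilde Q\big)
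 \ge\frac{\delta^2}4|\Pi F'^*Sk|^2 .
$$
Thus
$e^{-X/2}|\Pi F'^*Sh|^2\le4\sqrt2\,\delta^{-2}e^{-\tilde X/2}\sigma_{\tilde F}|p|^2$.
It remains to apply Lemma \ref{bottom} to $\tilde F$, with $Y=2L+\log2$.
\end{proof}

The following lemma is a weighted form of an embedding used in \cite{TW}.

\begin{lemma}\label{xiside}
Let $\zeta$ be an $\h$-valued function which is antianalytic in a
neighbourhood of $\overline\D$, and let $\xi=\Pi\zeta$. Then
$$
 \int_\D e^{X/2}\big(|b\xi|^2+|\dbar\xi|^2\big)\,d\mu
 \lesssim\delta^{-2n}(1+nL)\int_\T|\xi|^2\,dm .
$$
\end{lemma}

\begin{proof}
By (\ref{derivatives}), $\partial\xi=-\Phi F'\xi$, which is orthogonal to
$\ker F$. Hence $\partial|\xi|^2=\langle\xi,\dbar\xi\rangle$ and
$$
 \Delta|\xi|^2=|\dbar\xi|^2-\langle\xi,(\dbar\Phi)F'\xi\rangle
 =|\dbar\xi|^2-|b\xi|^2 .
$$
For a smooth real function $\varphi$, it follows that
\begin{equation}\label{laplace}
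 \Delta(e^\varphi|\xi|^2)=e^\varphi\Big(|\dbar\xi+(\dbar\varphi)\xi|^2
 +|\xi|^2\Delta\varphi-|b\xi|^2\Big).
\end{equation}
Let $K=2nL$, so that $0\le X\le K$. We take
$$
 \varphi=X+\chi,\qquad\chi=\frac{X+e^{-X/2}}{1+K} .
$$
Then $0\le\chi\le1$, $|\dbar\varphi|\le2|\partial X|$, and
$$
 \Delta\chi\ge\frac{\Delta X+e^{-X/2}|\partial X|^2}{4(1+K)} .
$$
Using $|b\xi|^2\le|\xi|^2\Delta X$ and (\ref{laplace}), we obtain
\begin{align*}
 e^{X/2}\big(|b\xi|^2+|\dbar\xi|^2\big)
 &\le e^X\Big(2|\dbar\xi+(\dbar\varphi)\xi|^2
 +8\big(\Delta X+e^{-X/2}|\partial X|^2\big)|\xi|^2\Big)\\
 &\le32(1+K)\,\Delta(e^\varphi|\xi|^2).
\end{align*}
Since $e^\varphi\le e^{K+1}=e\,\delta^{-2n}$, the claim follows from
(\ref{green}).
\end{proof}

\begin{theorem}\label{upper}
If $F\in H^\infty(\LL(\h,\C^n))$ satisfies (\ref{corona}), then
$$
 \kappa(F)\lesssim\delta^{-n-1}\sqrt{(1+L)(1+nL)} .
$$
\end{theorem}

\begin{proof}
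By a normal families argument, it suffices to treat the dilates $F(rz)$,
$r<1$. So the preceding lemmas apply. Let $h$ be a $\C^n$-valued polynomial,
and write
$$
 F^*h=v+\zeta\quad\text{on }\T,\qquad v=P_+(F^*h).
$$
The function $\zeta$ extends antianalytically to a neighbourhood of
$\overline\D$, and $\zeta(0)=0$. Put $\xi=\Pi\zeta$. Since $\Pi F^*=0$, we
have $\xi=-\Pi v$ on $\T$, and so $\|\xi\|_2\le\|v\|_2$. Further,
\begin{equation}\label{split}
 \|h\|_2^2=\int_\T\langle\Phi h,F^*h\rangle\,dm
 \le\delta^{-1}\|h\|_2\|v\|_2+\Big|\int_\T\langle\Phi h,\zeta\rangle\,dm\Big| .
\end{equation}
By (\ref{derivatives}),
$\dbar\langle\Phi h,\zeta\rangle=\langle Sh,F'\xi\rangle$. From $F\xi=0$ we
get $F\dbar\xi=0$, that is, $\dbar\xi=\Pi\dbar\xi$. Therefore
$$
 \Delta\langle\Phi h,\zeta\rangle
 =\langle S^{1/2}(h'-F'\Phi h),b\xi\rangle
 +\langle\Pi F'^*Sh,\dbar\xi\rangle .
$$
We apply (\ref{green}), the Cauchy--Schwarz inequality with the weights
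$e^{\mp X/2}$, and Lemmas \ref{hside} and \ref{xiside}. This gives
$$
 \Big|\int_\T\langle\Phi h,\zeta\rangle\,dm\Big|
 \lesssim\delta^{-n-1}\sqrt{(1+L)(1+nL)}\,\|h\|_2\|v\|_2 .
$$
The theorem now follows from (\ref{split}) and (\ref{toeplitz}).
\end{proof}

\section{Sharpness of the dimensional growth}

Let $z_0,z_1,\dots$ be independent and uniformly distributed on $\T$, and
let $\E$ denote expectation. By a \emph{Hardy martingale} with values in a
finite-dimensional space, we shall mean a constant $P_0$ together with
continuous functions $P_k$ on $\T^k\times\overline\D$, $1\le k\le N$, which
are analytic in the last variable and satisfy
$$
 P_k(z_0,\dots,z_{k-1},0)=P_{k-1}(z_0,\dots,z_{k-1}).
$$
Its \emph{range} $\mathcal R$ is the union of the ranges of $P_0,\dots,P_N$.
The following lemma is of a known type, see \cite{Bou,BS}. We need control
of the values in the whole disc, so we include a proof.

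\begin{lemma}\label{transfer}
Let $(P_k)_{k\le N}$ be a Hardy martingale, let $\Psi:\T^{N+1}\to\C^d$ be
continuous, and let $\varepsilon>0$. There are a polynomial $p$ and a
continuous map $\gamma:\T\to\T^{N+1}$, whose first coordinate is the
identity, such that
\begin{enumerate}
\item[(i)] $\operatorname{dist}(p(z),\mathcal R)<\varepsilon$ for all
$z\in\overline\D$;
\item[(ii)] $|p-P_N\circ\gamma|<\varepsilon$ on $\T$;
\item[(iii)] $|\int_\T\Psi\circ\gamma\,dm-\E\Psi|<\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
The case $N=0$ is trivial. For the inductive step, let $p$ and $\gamma$
correspond to $(P_k)_{k<N}$, to $\int\Psi\,dm(z_N)$ and to $\varepsilon/4$.
The function $P_N(\gamma(z),v)-P_{N-1}(\gamma(z))$ is continuous on
$\T\times\overline\D$, analytic in $v$, and zero for $v=0$. By Fej\'er's
theorem, it is uniformly within $\varepsilon/4$ of a function $vq(z,v)$,
where $q$ is a polynomial in $z$, $z^{-1}$ and $v$.

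Choose $r<1$ such that, for $r\le|z|\le1$ and $|v|\le1$, replacing $z$ by
$z/|z|$ changes $p(z)+vq(z,v)$ by less than $\varepsilon/4$. For a large
integer $l$, put
$$
 \tilde p(z)=p(z)+z^lq(z,z^l),\qquad\tilde\gamma(z)=(\gamma(z),z^l).
$$
Then $\tilde p$ is a polynomial, and $|\tilde p-p|<\varepsilon/4$ for
$|z|\le r$. For $r\le|z|\le1$, the value $\tilde p(z)$ is within
$3\varepsilon/4$ of $P_N(\gamma(z/|z|),z^l)$. This proves (i) and (ii).
Finally, by the Riemann--Lebesgue lemma,
$$
 \int_\T\Psi(\gamma(z),z^l)\,dm(z)\longrightarrow
 \int_\T\int_\T\Psi(\gamma(z),v)\,dm(v)\,dm(z)\qquad(l\to\infty),
$$
which gives (iii).
\end{proof}

We next describe the martingales to which the lemma will be applied. A
\emph{state} consists of an orthonormal basis $u_1,\dots,u_{n+1}$ of
$\C^{n+1}$, written as rows, of numbers $s_1,\dots,s_n>0$, and of a row
$c\in\C^n$. To a state we associate the $n\times(n+1)$ matrix $F$ with rows
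$F_i=s_iu_i$, as well as
\begin{equation}\label{state}
 \rho=(s_1\cdots s_n)^{-1},\qquad w=cF+\rho\,u_{n+1} .
\end{equation}
Note that the $s_i$ are the singular values of $F$.

Let $1\le j\le n$ and $\beta,\lambda\in\C$. The \emph{move}
$(j,\beta,\lambda)$ in the variable $z\in\overline\D$ replaces $F$ and $w$ by
\begin{gather*}
 \hat F_i=e^{\lambda z}s_iu_i\quad(i\ne j),\qquad
 \hat F_j=e^{\lambda z}s_j(u_j+\beta z\,u_{n+1}),\\
 \hat w=c\hat F+e^{-n\lambda z}\rho\,u_{n+1} .
\end{gather*}
These are analytic in $z$ and agree with $F$ and $w$ at $z=0$. They are again
associated with a state. Indeed, with $\nu=(1+|\beta z|^2)^{1/2}$, the
vectors
$$
 u_j^\circ=\nu^{-1}(u_j+\beta z\,u_{n+1}),\qquad
 u_{n+1}^\circ=\nu^{-1}(u_{n+1}-\overline{\beta z}\,u_j)
$$
are orthonormal, and
$u_{n+1}=\nu^{-1}(u_{n+1}^\circ+\overline{\beta z}\,u_j^\circ)$. Absorbing the
arguments of $e^{\lambda z}$ and $e^{-n\lambda z}$ into the basis vectors, we
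find that the new state has $\hat s_i=|e^{\lambda z}|s_i$ and $\hat c_i=c_i$
for $i\ne j$, while
\begin{equation}\label{move}
 \hat s_j=\nu\,|e^{\lambda z}|s_j,\qquad
 \hat c_j=c_j+\frac\rho{s_j}\,\frac{\overline{\beta z}}{\nu^2}\,
 e^{-(n+1)\lambda z} .
\end{equation}

Start from a fixed state with $c=0$, and perform $N$ moves in the variables
$z_1,\dots,z_N$. The parameters $\beta$ and $\lambda$ of the $k$th move may
depend continuously on $z_0,\dots,z_{k-1}$. Then $(F,w)$ is a Hardy
martingale. Let $g$ be a Hardy martingale whose values are columns in $\C^n$.
The process $cg$ is in general not a martingale, and we denote the final
value of $\E(z_0\,cg)$ by $D$.

\begin{lemma}\label{certificate}
In this situation, let $\rho$, $s_i$ and $g_i$ denote the final values, and
let $\varepsilon>0$. There are polynomials $\tilde F$ and $\tilde g$ with the
following properties.
\begin{enumerate}
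\item[(i)] On $\overline\D$, the values of $(\tilde F,\tilde g)$ are within
$\varepsilon$ of the range of $(F,g)$. On $\T$, they are within
$\varepsilon$ of the set of its final values.
\item[(ii)] $\int_\T\langle(\tilde F\tilde F^*)^{-1}\tilde g,\tilde g\rangle\,dm
\le\E\sum_i|g_i|^2s_i^{-2}+\varepsilon$.
\item[(iii)] Every $f\in H^2(\C^{n+1})$ with $\tilde Ff=\tilde g$ satisfies
$$
 |D|\le\big((\E\rho^2)^{1/2}+\varepsilon\big)\|f\|_2+\varepsilon .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{transfer} to $P=(F,w,g)$ and
$\Psi=(z_0\,cg,\ \rho^2,\ \sum_i|g_i|^2s_i^{-2})$, with a sufficiently small
$\varepsilon'$. Call the resulting polynomial $(\tilde F,\tilde w,\tilde g)$.
Then (i) and (ii) are clear. On $\T$, (\ref{state}) gives
$\tilde w=c\tilde F+\rho u_{n+1}+O(\varepsilon')$, where $c$, $\rho$ and
$u_{n+1}$ are evaluated at $\gamma(z)$. If $\tilde Ff=\tilde g$, then
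$$
 0=\int_\T z\,\tilde wf\,dm=\int_\T z\,c\tilde g\,dm
 +\int_\T z\big(\rho u_{n+1}+O(\varepsilon')\big)f\,dm .
$$
The first integral on the right is $D+O(\varepsilon')$. The Cauchy--Schwarz
inequality for the second one yields (iii).
\end{proof}

We can now prove the lower bound in (\ref{main}).

\begin{theorem}\label{lower}
For each $n\ge1$ and each $0<\delta<1$, there is a co-inner function
$\Theta\in H^\infty(\LL(\C^{n+1},\C^n))$ which satisfies (\ref{corona}) and
$$
 \kappa(\Theta)\gtrsim\delta^{-n-1}\sqrt{(1+L)(1+nL)} .
$$
\end{theorem}

\begin{proof}
Let $M=nL$, and let $C_0$ be the supremum of $\kappa(\Theta)$ over all
co-inner $\Theta$ of this size which satisfy (\ref{corona}). Clearly
$C_0\ge1$, and this suffices when $M\le10$. For $M>10$, we have
$\sqrt{(1+L)(1+M)}\lesssim M/\sqrt n+\sqrt M$. So it is enough to prove
\begin{equation}\label{two}
 C_0\gtrsim\delta^{-n-1}\frac M{\sqrt n}
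 \qquad\text{and}\qquad C_0\gtrsim\delta^{-n-1}\sqrt M .
\end{equation}
We use two variants, (A) and (B), of one construction.

\smallskip
\emph{The construction.} Call $x_i=n\log(s_i/\delta)$ the \emph{heights} of a
state. Condition (\ref{corona}) means that all heights lie in $[0,M]$. By
(\ref{move}), a move adds $n\re(\lambda z)$ to all heights, and a further
$\frac n2\log(1+|\beta z|^2)$ to $x_j$.

We start with all heights equal to $2$ and proceed in rounds of $n+1$ moves.
At the beginning of a round, all heights have a common value $x\in[2,M-2]$.
Put
$$
 \theta=\max(3-x,0),\qquad\beta=z_0\,(e^{2\theta/n}-1)^{1/2} .
$$
For $j=1,\dots,n$, we perform the move
$(j,\beta,-\sqrt\theta\,\tau_j/n)$ in the next available variable $z$. The
numbers $\tau_j$ and the martingale $g$ are chosen as follows.
\begin{enumerate}
\item[(A)] Let $v_0=0$, and define recursively
$$
 \tau_j=\frac{1-|v_{j-1}|}{2\sqrt n},\qquad v_j=v_{j-1}-\tau_j\re z .
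$$
Let $g$ be the constant vector with all entries equal to $n^{-1/2}$.
\item[(B)] Let $\tau_j=v_j=0$. The martingale $g$ is $0$ at the beginning of
the first round, and the $j$th move of each round adds $\sqrt{\theta/n}\,z$
to its $j$th entry.
\end{enumerate}
In both variants $|v_j|\le1$, also when the current variable lies inside the
disc. If $\theta=0$, these $n$ moves change nothing. If $\theta>0$, then
$x+\theta=3$, and all heights stay in $[1,4]$ during these moves. Afterwards,
they have the common value
$$
 x'=x+\theta+\sqrt\theta\,v_n\in[2,M-2].
$$
The round ends with the move $(1,0,d/n)$, where $d=\min(x'-2,\,M-2-x')$. It
leaves $c$ and $g$ unchanged, and it takes the common height to
$x'+d\re z\in[2,M-2]$.

All parameters depend continuously on the earlier variables. All heights
which occur lie in $[1,M-2]$, so the singular values stay in a compact subset
of $(\delta,1)$.

\smallskip
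\emph{The limit.} We index the rounds by $r=0,1,\dots$. The sequence
$x^{(0)},x'^{(0)},x^{(1)},x'^{(1)},\dots$ is a bounded submartingale. Its
conditional expected increments are alternately $\theta_r$ and $0$. Hence it
converges almost surely and in $L^2$ to a limit $x_\infty$, and
$$
 \E\sum_r\theta_r=\E x_\infty-2 .
$$
In particular $\theta_r\to0$, so $x_\infty\ge3$. Moreover,
$\E d_r^2=2\E|x^{(r+1)}-x'^{(r)}|^2\to0$, so $x_\infty\in\{2,M-2\}$. Thus
$x_\infty=M-2$ almost surely. We conclude that
\begin{equation}\label{limit}
 \E\sum_r\theta_r=M-4\ge\frac M2,\qquad s_i\to e^{-2/n},\qquad\rho\to e^2,
\end{equation}
and the convergence is bounded. In variant (A), $|g|=1$. In variant (B), $g$
converges in $L^2$, and its limit satisfies $\E|g_\infty|^2=M-4$.

\smallskip
\emph{The growth of $D$.} Consider the $j$th move of a round with $\theta>0$.
Since the heights are at most $4$,
$$
 \frac\rho{s_j}=\delta^{-n-1}\exp\Big(-\frac1n\sum_ix_i-\frac{x_j}n\Big)
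 \ge e^{-8}\delta^{-n-1},\qquad
 \frac{|\beta|}{1+|\beta|^2}\ge e^{-2}\sqrt{\frac\theta n} .
$$
Note also that $z_0\overline\beta=|\beta|$.

In variant (A), the coefficient of $z$ in $e^{-(n+1)\lambda z}$ is
$\frac{n+1}n\sqrt\theta\,\tau_j$. By (\ref{move}), the conditional expected
increment of $z_0\,cg$ in this move equals
$$
 \frac\rho{s_j}\cdot\frac{|\beta|}{1+|\beta|^2}\cdot
 \frac{n+1}n\sqrt\theta\,\tau_j\cdot\frac1{\sqrt n}
 \ \ge\ e^{-10}\delta^{-n-1}\,\frac{\theta\,\tau_j}n .
$$
Conditionally on the earlier rounds, $(v_j)$ is a martingale with
$\E v_j^2\le1/8$. So the conditional expectation of $\tau_j$ is at least
$1/(4\sqrt n)$. Summing over $j$ and over the first $r$ rounds, and using
(\ref{limit}), we find that the corresponding quantity $D=D_r$ is real and
\begin{equation}\label{driftA}
 \liminf_{r\to\infty}D_r\gtrsim\delta^{-n-1}\frac M{\sqrt n} .
\end{equation}

In variant (B) we have $\lambda=0$ in this move, and the conditional expected
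increment of $z_0\,cg$ equals
$$
 \frac\rho{s_j}\cdot\frac{|\beta|}{1+|\beta|^2}\cdot\sqrt{\frac\theta n}
 \ \ge\ e^{-10}\delta^{-n-1}\,\frac\theta n .
$$
Therefore
\begin{equation}\label{driftB}
 \liminf_{r\to\infty}D_r\gtrsim\delta^{-n-1}M .
\end{equation}

\smallskip
\emph{Passage to the disc.} Stop after $r$ rounds, and let $\tilde F$ and
$\tilde g$ be given by Lemma \ref{certificate}. For small $\varepsilon$, the
function $\tilde F$ satisfies (\ref{corona}) on $\overline\D$. By the matrix
Fej\'er--Riesz theorem, $\tilde F\tilde F^*=OO^*$ on $\T$, where $O$ is an
$n\times n$ matrix polynomial which is invertible on $\overline\D$. Then
$\Theta=O^{-1}\tilde F$ is co-inner. It satisfies (\ref{corona}), because
$\|O(z)\|\le1$ on $\D$.

If $\Theta G=I$, then $f=GO^{-1}\tilde g$ solves $\tilde Ff=\tilde g$, and
$$
 \|f\|_2^2\le\|G\|_\infty^2
 \int_\T\langle(\tilde F\tilde F^*)^{-1}\tilde g,\tilde g\rangle\,dm .
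$$
We use parts (ii) and (iii) of Lemma \ref{certificate} and let
$\varepsilon\to0$. This gives
$$
 D_r\le C_0\,(\E\rho^2)^{1/2}\Big(\E\sum_i|g_i|^2s_i^{-2}\Big)^{1/2}.
$$
By (\ref{limit}), the upper limit of the right-hand side as $r\to\infty$ is
at most $e^4C_0$ in variant (A), and at most $e^4C_0\sqrt M$ in variant (B).
Together with (\ref{driftA}) and (\ref{driftB}), this proves (\ref{two}).
\end{proof}

Theorems \ref{upper} and \ref{lower} establish (\ref{main}). We record three
consequences. The first is the case $n=1$ of Theorem \ref{lower}.

\begin{corollary}
For each $0<\delta<1$, there are $f_1,f_2\in H^\infty$ satisfying
(\ref{scalar}) such that every solution $g_1,g_2\in H^\infty$ of
$f_1g_1+f_2g_2=1$ has
$$
 \|(g_1,g_2)\|_\infty\gtrsim\delta^{-2}\Big(1+\log\frac1\delta\Big).
$$
\end{corollary}

\begin{corollary}
For each $0<\delta<1$, there is an operator-valued co-inner function which
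satisfies (\ref{corona}) and has no bounded analytic right inverse.
\end{corollary}

\begin{proof}
Take the direct sum of the functions $\Theta_n$, $n\ge1$, from Theorem
\ref{lower}. The diagonal blocks of a bounded right inverse would be
uniformly bounded right inverses of the $\Theta_n$. This is impossible, since
$\kappa(\Theta_n)\to\infty$.
\end{proof}

\begin{corollary}
Let $\Theta\in H^\infty(\LL(\h,\C^n))$ be co-inner with
$\|\Theta^*\|_*^2\le1-\delta^2$. Then
$$
 1-\|H_{\Theta^*}\|^2\gtrsim\frac{\delta^{2n+2}}{(1+L)(1+nL)},
$$
and this estimate is sharp for all $n$ and $\delta$.
\end{corollary}

\begin{proof}
Combine (\ref{dictionary}) with Theorems \ref{upper} and \ref{lower}.
\end{proof}

\section{Ideals of $H^\infty$}

The theorem below is the converse of the result of \cite{T4} quoted in the
introduction. Together they show that, for nonincreasing $\psi$, condition
(\ref{ideal}) guarantees membership in the ideal exactly when $\psi$ is
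integrable.

\begin{theorem}
Let $\psi:[0,\infty)\to[0,\infty)$ be nonincreasing with
$\int_0^\infty\psi=\infty$. Then there are $f_1,f_2,g\in H^\infty$ such that
$F=(f_1,f_2)$ satisfies $|F|\le1$ and (\ref{ideal}), but $g$ does not belong
to the ideal generated by $f_1$ and $f_2$.
\end{theorem}

\begin{proof}
Let $\mathcal A$ be the set of all $(F,g)\in\C^2\times\C$ with $0<|F|\le1$
and $|g|\le|F|^2\psi(\log|F|^{-2})$. Put
$$
 \psi_k=\psi((k+3)\log2)>0,\qquad a_k=2^{-k-4}\psi_k\qquad(k\ge0).
$$
Then $\sum_k\psi_k=\infty$ and $t_k:=a_k/a_{k+1}\ge2$.

We first construct polynomial examples. Take $n=1$, write $s=s_1$, and start
from a state with $s^2=2^{-N-1}$ and $c=0$, and from $g=a_N$. For
$k=N-1,\dots,0$, perform the move $(1,\,z_0g/|g|,\,0)$ in the next variable
$z$, and replace $g$ by
$$
 g\,\frac{1+t_kz}{1+z/t_k} .
$$
For $z\in\T$, this step takes $(s^2,|g|)$ from $(2^{-k-2},a_{k+1})$ to
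$(2^{-k-1},a_k)$. For $z\in\overline\D$, we have
$2^{-k-2}\le s^2\le2^{-k-1}$ and $|g|\le a_k$. The open set
$$
 \{(F,g):\ 2^{-k-3}<|F|^2<1,\ |g|<2a_k\}
$$
is contained in $\mathcal A$. So the range of $(F,g)$ is a compact subset of
the interior of $\mathcal A$. By (\ref{move}), the conditional expected
increment of $z_0\,cg$ in this step is
$$
 2^{k+2}\cdot\tfrac12\,a_{k+1}\big(t_k-t_k^{-1}\big)
 \ge\tfrac34\,2^{k+1}a_k=\tfrac3{32}\psi_k .
$$
Thus $D\to\infty$ as $N\to\infty$. The final values satisfy $\rho=\sqrt2$,
$|F|^2=1/2$ and $|g|=a_0$.

Lemma \ref{certificate} now provides, for each $l\ge1$, a polynomial pair
$P_l=(F_l,g_l)$ with the following properties.
\begin{enumerate}
\item[(a)] For some $\eta_l>0$, all points within distance $\eta_l$ of
$P_l(\overline\D)$ belong to $\mathcal A$.
\item[(b)] The equation $F_lf=g_l$ has no analytic solution with
$\|f\|_\infty\le l$.
\item[(c)] $P_l(1)=P_\infty:=((2^{-1/2},0),a_0)$.
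\end{enumerate}
To achieve (c), we multiply $\tilde F$ by a constant unitary matrix, and then
$\tilde F$ and $\tilde g$ by scalars whose moduli tend to $1$ as
$\varepsilon\to0$. For large $N$ and small $\varepsilon$, this does not
affect (a) and (b).

It remains to glue these examples together. Map $\D$ conformally onto the
upper half-plane so that $1$ goes to $\infty$, and keep the same notation.
By (b) and Montel's theorem, there are a compact subset $E_l$ of the
half-plane and a number $\eta_l'>0$ such that no analytic $f$ with
$\|f\|_\infty\le l$ satisfies $|F_lf-g_l|\le\eta_l'$ on $E_l$. Choose
$\varepsilon_l>0$ with
$$
 \varepsilon_{l+1}\le\varepsilon_l/2,\qquad2\varepsilon_l\le\eta_l,\qquad
 2(l+1)\varepsilon_l\le\eta_l' .
$$
By (c), there is a half-disc $B_l\supseteq E_l$ outside which
$|P_l-P_\infty|\le\varepsilon_l$. Next, choose real numbers $y_l\to\infty$
inductively, such that the sets $y_l+B_l$ are pairwise disjoint and
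$$
 \sum_{i<l}|P_i(z-y_i)-P_\infty|\le\varepsilon_l\qquad(z\in y_l+B_l).
$$
Define
$$
 (F,g)(z)=P_\infty+\sum_{l\ge1}\big(P_l(z-y_l)-P_\infty\big).
$$
The series converges locally uniformly. On $y_l+B_l$, the sum is within
$2\varepsilon_l$ of $P_l(z-y_l)$. Outside all these sets, it is within
$2\varepsilon_1$ of $P_\infty$. By (a), all values of $(F,g)$ lie in
$\mathcal A$. In particular, $F$ and $g$ are bounded and satisfy
(\ref{ideal}).

Suppose that $Ff=g$ with $f$ bounded and analytic, and take
$l\ge\|f\|_\infty$. Then
$$
 |F_l(z)f(z+y_l)-g_l(z)|\le2(l+1)\varepsilon_l\le\eta_l'\qquad(z\in E_l),
$$
which contradicts the choice of $E_l$ and $\eta_l'$.
\end{proof}

\end{document}
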